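\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\avg}{\mathop{\rm avg}\nolimits}
\title{\Large\sf A Liouville theorem and a universal bound\\ for the energy critical heat equation in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the bounded nonnegative ancient solutions of $u_t=\Delta u+u^{\frac{n+2}{n-2}}$ in $\R^n$ for $n=4,5$, with no assumption of symmetry, decay or finite energy. They are zero, the ODE solution, the ground state, and the two solutions on its unstable manifold. For $n=5$ we deduce that every nonnegative solution with lifespan $T\le\infty$ satisfies $\|u(t)\|_\infty\le C(\|u_0\|_\infty+(T-t)^{-3/4})$ with an absolute constant $C$.
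\end{abstract}

\section{Introduction}
We study the heat equation with a power nonlinearity
\begin{equation}\label{eq}
u_t=\Delta u+|u|^{p-1}u\qquad\text{in }\R^n.
\end{equation}
If a solution is magnified at points where it becomes large, the limit is a bounded solution defined for all negative times, which is called an ancient solution. A list of the ancient solutions is therefore a list of the possible mechanisms of concentration. For $p<p_{\rm S}=\frac{n+2}{n-2}$ and nonnegative solutions, the list is known. By the theorems of Quittner \cite{Qu} and Merle and Zaag \cite{MZ}, it consists of zero and the ODE solution, and this yields universal blowup estimates.

At $p=p_{\rm S}$ the equation has a family of ground states, and they can concentrate faster than the ODE solution. Such type II blowups were predicted for $n\le6$ by Filippas, Herrero and Vel\'azquez \cite{FHV}. They were constructed for $n=4$ by Schweyer \cite{Sc}, and for $n=5$ by del Pino, Musso and Wei \cite{dPMW} and Harada \cite{Ha}. In \cite{Ha} a ground state on a negative background shrinks with any of the speeds $(T-t)^{-3k}$. It is natural to ask whether the ground state is the only new object at the critical exponent, and whether it can concentrate at all when there is no negative background.

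The known answers need additional hypotheses. For $n\ge7$, Collot, Merle and Rapha\"el \cite{CMR1} classify the ancient solutions which stay near the ground states in $\dot H^1$, and Wang and Wei \cite{WW} exclude type II blowup of nonnegative solutions. The recent rigidity theorems \cite{KM,JK,Ki} concern radial solutions of bounded energy. For $p>p_{\rm S}$, see Pol\'a\v cik and Quittner \cite{PQ} for radial solutions, and Wang, Wei and Wu \cite{WWW} for solutions near the ODE solution. There are also examples. Fila and Yanagida \cite{FY} connect the ground state to zero, and they find positive homoclinic orbits for $p$ above $p_{\rm S}$. Sun, Wei and Zhang \cite{SWZ} construct positive ancient bubble towers for $p=p_{\rm S}$ and $n\ge7$, which are unbounded as $t\to-\infty$.

In this paper we give the complete list for $p=p_{\rm S}$ and $n=4,5$.

\section{Main result}
From now on $p=p_{\rm S}$, $a=\frac{n-2}2$ and $\kappa=(p-1)^{-\frac1{p-1}}$. The equation is invariant under translations and under the scaling $u_R(x,t)=R^au(Rx,R^2t)$. Put
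\[
Q(x)=\Bigl(1+\frac{|x|^2}{n(n-2)}\Bigr)^{-a},\qquad Q_{\xi,\lambda}(x)=\lambda^{-a}Q\Bigl(\frac{x-\xi}\lambda\Bigr).
\]
Let $Q^\pm(x,t)$ be the two radial solutions which leave $Q$ at $t=-\infty$ (Lemma \ref{L:pm}). The solution $Q^+$ increases and blows up, and $Q^-$ decreases to zero.

\begin{thm}\label{T1}
Let $n=4$ or $5$, and let $u$ be a bounded nonnegative solution of \eqref{eq} in $\R^n\times(-\infty,0]$. Then, up to translations in $(x,t)$ and scaling, $u$ is a restriction of one of
\[
0,\qquad\kappa(-t)^{-\frac1{p-1}},\qquad Q,\qquad Q^+,\qquad Q^-.
\]
In particular, $Q$ and $Q^-$ are the only bounded positive solutions in $\R^n\times\R$, and there is no homoclinic or nonstationary periodic orbit.
\end{thm}

\begin{thm}\label{T2}
Let $n=5$. There is an absolute constant $C$ such that every solution of \eqref{eq} with data $0\le u_0\in L^\infty(\R^5)$ and maximal existence time $T\in(0,\infty]$ satisfies
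\[
\|u(t)\|_\infty\le C\bigl(\|u_0\|_\infty+(T-t)^{-\frac34}\bigr)\qquad\text{for }0<t<T.
\]
In particular, every global nonnegative solution is bounded by $C\|u_0\|_\infty$.
\end{thm}

\begin{rem}\rm
Theorem \ref{T1} is a parabolic form of the theorem of Caffarelli, Gidas and Spruck \cite{CGS}. Theorem \ref{T2} confirms, for all bounded data, the absence of infinite time blowup predicted for radial data by Fila and King \cite{FK}. It is false for $n=4$ \cite{WZZ}. Both theorems are false for sign-changing solutions, by \cite{Di} and \cite{Ha}. We do not treat $n=3$. For $n\ge6$ our proof does not work, and we do not know the classification.
\end{rem}

\begin{rem}\rm
A bounded solution may a priori contain infinitely many bubbles, which are repeatedly created and destroyed. The main step is to exclude this. As in \cite{Qu}, we combine the energy with an elliptic theorem. However, for $n=4,5$ two distant bubbles influence each other only after a time which is long compared with the square of their distance, and the usual localized energy gives no information for such times. Our new tool is a localized energy inequality whose error is sublinear in the number of bubbles (Proposition \ref{P:loc}). Its proof adapts the identity of Obata \cite{Ob}, in the $P$-function form used for elliptic equations in \cite{CM,CFP}. The principle that a bubble expands on a positive background is taken from \cite{FHV,WW}, and the analysis near a single ground state follows \cite{CMR1}.
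\end{rem}

\section{Preliminary}
Throughout the paper $n\in\{4,5\}$, so that $p>2$. Solutions are classical and positive. An \emph{ancient solution} is one which is bounded on $\R^n\times(-\infty,0]$; its derivatives are then bounded too. We write
\[
C_r(x,t)=B_r(x)\times(t-r^2,t],\qquad\cD(\Omega)=\iint_\Omega u_t^2\,dxdt,\qquad\la x\ra=(1+|x|^2)^{\frac12}.
\]
The quantity $\cD$ is scale invariant. We fix a radial cut off function $\chi$, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$, and put $\chi_R=\chi(\cdot/R)$. The constants in $\lesssim$ do not depend on the solution.

We often use the doubling lemma of \cite{PQS}. Suppose that $u(x,t)=\ell^{-a}$ and that $u$ is bounded on $C_{K\ell}(x,t)$. Then this cylinder contains a cylinder $C_{K\ell'/4}(x',t')$ with $u(x',t')=\ell'^{-a}\ge\ell^{-a}$, on which $u\le2^a\ell'^{-a}$. The same holds for two-sided cylinders.

\subsection{The ground state}
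Every positive stationary solution is one of the $Q_{\xi,\lambda}$ \cite{CGS}. Put
\[
S=\int Q^{p+1},\qquad E(u)=\int\Bigl(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Bigr),\qquad\Lambda Q=aQ+y\cdot\nabla Q,
\]
so that $E(Q)=S/n$. Further, put
\[
V=pQ^{p-1},\qquad H=\Delta+V,\qquad{\sf N}(\varphi)=(Q+\varphi)^p-Q^p-V\varphi\ge0.
\]
The operator $H$ has exactly one positive eigenvalue $\mu$. Its eigenfunction $Y>0$, with $\|Y\|_2=1$, is radial and decays exponentially. The solutions of $H\psi=0$ which vanish at infinity form the space $\cK={\rm span}\{\Lambda Q,\pa_1Q,\dots,\pa_nQ\}$. We say that $\varphi$ is \emph{orthogonal} if $\int\varphi\chi k=0$ for all $k\in\cK$. For orthogonal $\varphi\in\dot H^1$,
\begin{equation}\label{coer}
\int(|\nabla\varphi|^2-V\varphi^2)\ge c\|\nabla\varphi\|_2^2-C\Bigl(\int\varphi Y\Bigr)^2.
\end{equation}
See \cite{BE,CMR1} for these facts. For any solution $u$, the number $\alpha=\int(u-Q)Y$ satisfies
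\begin{equation}\label{crit}
\alpha'\ge\mu\alpha+c\,\alpha_+^p,
\end{equation}
by Jensen's inequality. Thus $\alpha>0$ forces blowup within a time which depends only on $\alpha$.

The next lemma is essentially known \cite{FY,CMR1}.

\begin{lem}\label{L:pm}
There are solutions $Q^\pm=Q\pm e^{\mu t}Y+O(e^{2\mu t}Y)$ as $t\to-\infty$. The solution $Q^+$ is increasing and blows up, and $Q^-$ is global and decreases to zero. An ancient solution with $\|u(t)-Q\|_{p+1}=O(e^{\mu t})$ is $Q$ or a time translate of $Q^\pm$.
\end{lem}
\begin{proof}
For large $K$ and very negative $t$, the function $Q\pm e^{\mu t}Y$ is a subsolution, and $Q\pm e^{\mu t}Y+Ke^{2\mu t}Y$ is a supersolution. This gives $Q^\pm$. Comparison with their time translates gives the monotonicity, and \eqref{crit} shows that $Q^+$ blows up. The limit of $Q^-$ is a stationary solution below $Q$, so it is zero.

Let $\psi=u-Q$. Parabolic smoothing gives $\|\psi\|_\infty=O(e^{\mu t})$, and hence $\|V\psi\|_2=O(e^{\mu t})$ and $\|{\sf N}(\psi)\|_2=O(e^{2\mu t})$. Duhamel's formula for $\Delta$ gives $\|\psi\|_2=O(e^{\mu t})$. The one for $H$ then gives $\psi=ce^{\mu t}Y+O(e^{2\mu t})$ in $L^2$. The difference $h$ of two solutions with the same $c$ satisfies $\|h\|_2=O(e^{2\mu t})$ and $\frac d{dt}\|h\|_2\le(\mu+Ce^{\mu t})\|h\|_2$. Hence $h=0$.
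\end{proof}

\subsection{Estimates of Kaplan type}
\begin{lem}\label{L:kap}
If $u$ exists on $[t,t+s]$, then $e^{s\Delta}u(t)\le\kappa s^{-a/2}$. In particular, an ancient solution satisfies
\begin{equation}\label{kap}
\avg_{B_r(x)}u(t)\lesssim r^{-a}\qquad\text{for }t\le-r^2.
\end{equation}
Let $\tau\le-1$ and $\beta=(e^\Delta u(\tau))(z)\le\kappa$. For $1<q<p$ and $0<\epsilon<1$ there is $\delta=\delta(q)>0$ such that, on $B_2(z)\times(\tau-1,\tau)$,
\begin{equation}\label{mass}
\iint(u+u^p)\lesssim\beta,\qquad\iint u^q\lesssim\beta^{1+\delta},\qquad\iint\frac{|\nabla u|^2}{u^{1+\epsilon}}\lesssim\beta^{1-\epsilon}.
\end{equation}
\end{lem}
\begin{proof}
The function $h(\sigma)=(e^{(s-\sigma)\Delta}u(t+\sigma))(x)$ satisfies $h'\ge h^p$, which gives the first claim. Duhamel's formula gives $\sup_t\int u+\iint u^p\lesssim\beta$ on $B_3(z)\times(\tau-2,\tau)$. By the $L^1$ theory of the heat equation, $\|u\|_{L^{q_0}}\lesssim\beta$ on the smaller cylinder for some $q_0>1$. Interpolation gives the second bound in \eqref{mass}. For the third one, multiply \eqref{eq} by $u^{-\epsilon}$ times the square of a cut off function.
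\end{proof}

\subsection{Self-similar variables}
For a center $(x_0,T)$ put $y=(x-x_0)/\sqrt{T-t}$, $\tau=-\log(T-t)$, $w=(T-t)^{a/2}u$ and $\rho=e^{-|y|^2/4}$. The energy of Giga and Kohn \cite{GK} is
\[
F_{x_0,T}(t)=\int\Bigl(\frac{|\nabla u|^2}2+\frac{au^2}{4(T-t)}-\frac{u^{p+1}}{p+1}\Bigr)\rho\,dx,\qquad\frac{dF}{d\tau}=-\int w_\tau^2\rho\,dy.
\]
For an ancient solution and $T\le0$, we have $F\to0$ as $t\to T$, and hence $F\ge0$. Multiply the equation $w_\tau=\Delta w-\frac y2\cdot\nabla w-\frac a2w+w^p$ by $w\rho$, $|y|^2w\rho$ and $(y\cdot\nabla w)\rho$. This gives
\begin{gather}
F=\frac1n\int w^{p+1}\rho-\frac12\int ww_\tau\rho,\label{GK1}\\
\int\Bigl(|y|^2\bigl(w^{p+1}-|\nabla w|^2-\tfrac n4w^2\bigr)+nw^2\Bigr)\rho=\int|y|^2ww_\tau\rho,\label{GK2}\\
\frac1{2n}\int|y|^2|\nabla w|^2\rho=-\int w_\tau\Bigl(y\cdot\nabla w+aw-\frac a{2n}|y|^2w\Bigr)\rho.\label{GK3}
\end{gather}
We also use the theorem of Merle and Zaag \cite{MZ}, which remains true for $p=p_{\rm S}$ (see \cite{CMR2}).

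\begin{pro}\label{P:MZ}
An ancient solution with $\sup_{t<0}|t|^{a/2}\|u(t)\|_\infty<\infty$ equals $\kappa(T-t)^{-a/2}$ for some $T>0$.
\end{pro}

\section{Formal motion of bubbles}
This section only explains the proof. Let $n=5$. The computation in \cite[Section 4]{Ha} shows that a bubble $Q_{\xi,\lambda}$ on a background $b$ obeys $(\sqrt\lambda)'\approx cb$ with $c>0$. For a positive solution the background is generated by the other bubbles, so that
\[
(\sqrt{\lambda_i})'\approx c\sum_{j\ne i}\lambda_j^{3/2}|\xi_i-\xi_j|^{-3}.
\]
Thus two bubbles make each other shrink as $t$ decreases, and $u$ becomes unbounded. The only escape is that, backward in time, a bubble disappears in an event which dissipates a definite amount of energy.

We exclude such events by starting at a time when a localized energy is almost maximal. Before this time, all dissipation must be paid for by the energy which enters from outside. For $N$ bubbles of unit size in a ball of radius $R$, the usual estimate of this flux excludes events for a time $R^2/N$. The bubbles need the time $R^3/N$ to shrink. So we need a much better estimate of the flux.

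\section{Localized energy}
\subsection{The energy inequality}
Put $\eta=\la x\ra^{-10}$ and
\[
\cE(t)=\int\Bigl(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Bigr)\eta-\frac14\int u^2\Delta\eta,\qquad D(t)=\int u_t^2\eta.
\]
Multiplying \eqref{eq} by $u\eta$, we see that
\begin{equation}\label{Eid}
\cE=\frac1n\int u^{p+1}\eta-\frac12\int uu_t\eta.
\end{equation}
Let $\sigma_*=6-\frac4a$. Thus $\sigma_*=2$ for $n=4$, and $\sigma_*=p+1$ for $n=5$. Define
\[
\omega=\Bigl(\frac{|\nabla u|^2}u+u^p\Bigr)^{\frac45}u^{\frac{\sigma_*}5}+u^{2-\frac2{3a}}+u^2.
\]

\begin{pro}\label{P:loc}
Every ancient solution satisfies $\cE'\le-\frac12D+C\int\omega\eta$.
\end{pro}
\begin{proof}
We have $\cE'=-D-\int u_t\nabla u\cdot\nabla\eta-\frac12\int uu_t\Delta\eta$, and only the second term needs an estimate. Put
\[
v=u^{-1/a},\qquad P=\frac1v\Bigl(|\nabla v|^2+\frac4{n(n-2)}\Bigr),\qquad M=D^2v-\frac P2I.
\]
The matrix $M$ vanishes for the ground states. The equation becomes ${\rm tr}\,M=v_t$. Moreover $\nabla P=2M\nabla v/v$, and so ${\rm div}\,M=\nabla v_t+(n-1)M\nabla v/v$. It follows that, for vector fields $X$,
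\begin{equation}\label{obata}
\int v^{1-n}(M-v_tI):DX=-(n-1)\int v^{-n}v_t\nabla v\cdot X.
\end{equation}
Note that
\[
u_t^2=a^2v^{-n}v_t^2,\qquad u_t\nabla u=a^2v^{-n}v_t\nabla v,\qquad u^2=v^{2-n},\qquad|\nabla v|^2\le vP.
\]
Since $u>0$ has a bounded Hessian, $|\nabla u|^2/u$ and $v^{-n/2}|M|$ are bounded. This justifies \eqref{obata} for the two fields used below.

For $K\ge1$ put $q=Kv^{5/3}$ and $W=P+q$. Then
\[
W\gtrsim1,\qquad vW^{-3/5}\le K^{-3/5},\qquad\nabla W=\bigl(2M+\tfrac53qI\bigr)\frac{\nabla v}v.
\]

First take $X=\eta W^{-3/5}\nabla v$. We have
\begin{align*}
&(M-v_tI):\Bigl(M+\frac P2I-\frac3{5W}\nabla v\otimes\nabla W\Bigr)\\
&\qquad\ge|M|^2-\frac65\|M\|_{\rm op}^2-C\Bigl(|v_t||M|+P|v_t|+|M|\frac{Pq}W\Bigr).
\end{align*}
Here $\|M\|_{\rm op}\le(\frac{n-1}n)^{1/2}|M|+|v_t|$, and $\frac65\cdot\frac{n-1}n\le\frac{24}{25}<1$. Hence \eqref{obata} and Young's inequality give
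\[
\mathcal I:=\int v^{1-n}W^{-\frac35}|M|^2\eta\lesssim\int v^{1-n}W^{-\frac35}\Bigl(v_t^2+P|v_t|+\frac{P^2q^2}{W^2}+vP\Bigr)\eta.
\]
Put $\omega_1=v^{2-n}W^{-6/5}P^2$. Then $\omega_1\le u^2P^{4/5}\lesssim\omega$, because $uP/v$ is comparable to $|\nabla u|^2/u+u^p$. We also have $(q/W)^2\le K^{3/5}vW^{-3/5}$. The four terms above therefore give
\begin{equation}\label{I}
\mathcal I\lesssim K^{-\frac35}D+\int\bigl(|u_t|\sqrt{\omega_1}+K^{\frac35}\omega_1+u\sqrt{\omega_1}\bigr)\eta.
\end{equation}

Next take $X=\nabla\eta-2W^{-1}D^2\eta\,\nabla v$. Since $I-2D^2v/W=(qI-2M)/W$, we have $|DX|\lesssim\eta W^{-1}(|M|+q+|\nabla v|)$. Also $|u_t\nabla u\cdot(\nabla\eta-X)|\lesssim u|u_t|\eta$. So \eqref{obata} gives
\begin{align*}
\Bigl|\int u_t\nabla u\cdot\nabla\eta\Bigr|&\lesssim\int u|u_t|\eta+\int v^{1-n}W^{-1}(|M|^2+q^2+vP)\eta\\
&\lesssim\mathcal I+\int\bigl(u|u_t|+Ku^{2-\frac2{3a}}+u^2\bigr)\eta.
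\end{align*}
We insert \eqref{I}, fix $K$ large, and apply Young's inequality.
\end{proof}

\subsection{Size of the error}
Let $\cE_z$ be $\cE$ with $\eta$ replaced by $\eta(\cdot-z)$. For an ancient solution put
\[
N=N(u)=1+\sup_{z\in\R^n,\ t\le-1}\cE_z(t)_+<\infty.
\]

\begin{lem}\label{L:err}
For $\tau\le-1$ and $\beta$ as in Lemma \ref{L:kap}, we have on $B_2(z)\times(\tau-1,\tau)$
\begin{equation}\label{cyl}
\iint(|\nabla u|^2+u^{p+1})\lesssim N,\qquad\iint\omega\lesssim\begin{cases}\beta^{1+\delta}&(n=4),\\\beta^{7/9}N^{2/9}&(n=5),\end{cases}
\end{equation}
where $\delta\in(0,\frac14]$ is fixed. If $\tau\le-2$, then also $\iint u_t^2\lesssim N$.
\end{lem}
\begin{proof}
Integrate \eqref{Eid} against a cut off function in time. By \eqref{mass} we have $\iint u^2\lesssim1$, and we get the first bound for $\tau\le-2$. It follows that $F_{z,0}(t)\lesssim N$ for $t\ge-3$. The same argument with \eqref{GK1} then gives the first bound for $\tau\le-1$.

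Let $n=4$. All pure powers of $u$ in $\omega$ have exponents in $(1,p)$. The remaining term is $(|\nabla u|^2u^{-1-\epsilon})^{4/5}(u^{2+4\epsilon})^{1/5}$. So H\"older's inequality and \eqref{mass}, with $\epsilon$ small, give the claim.

Let $n=5$. Splitting at the level $u=N/\beta$ gives $\iint|\nabla u|^2/u\lesssim\beta(N/\beta)^\epsilon$. Hence $\iint\omega\lesssim\beta(N/\beta)^{\frac15+\epsilon}$, and we take $\epsilon=\frac1{45}$.

The last claim follows by integrating Proposition \ref{P:loc} against a cut off function in time.
\end{proof}

The error produced at a point $z$ is felt near the origin only after a delay, and we build this delay into the energy. Let $\Omega_z$ be the unit cube with center $z\in\mathbb Z^n$, and let $\tau_z=1+\la z\ra^2$. With a large constant $C_0$, put $\omega_z(t)=C_0\eta(z)\int_{\Omega_z}\omega\,dx$ and
\[
\tilde\cE(t)=\cE(t)-\sum_z\int_0^1\!\!\int_{t-\tau_z-s}^t\omega_z\,dt'ds,\qquad L(t)=\sum_z\int_{t-\tau_z-1}^{t-\tau_z}\omega_z\,dt'.
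\]
For $t\le-1$, Proposition \ref{P:loc} and \eqref{cyl} give
\begin{equation}\label{lag}
\tilde\cE'\le-\tfrac12D+L,\qquad0\le\cE-\tilde\cE\lesssim N^{2/9},\qquad L\lesssim N^{2/9}.
\end{equation}
Fix a ball $B$ and put $b(t)=\min_{\bar B}u(t)$. Comparing the heat kernels at the times $1$ and $\tau_z$, we get $(e^\Delta u(t-\tau_z))(z)\lesssim\la z\ra^nb(t)$. Summing \eqref{cyl} over $z$, and noting that $b\lesssim1$, we obtain
\begin{equation}\label{Lb}
L\lesssim b^{1+\delta}\lesssim1\quad(n=4),\qquad L\lesssim b^{7/9}N^{2/9}\quad(n=5).
\end{equation}
The constants here depend on $B$.

Finally we locate the energy at a fixed time $t\le-1$. By \eqref{eq} and \eqref{kap}, we have $\int u^p\eta\lesssim1+D^{1/2}$, and hence $\int u|u_t|\eta\lesssim D^{1/2}+D^{3/4}$. We multiply \eqref{Eid} for $\cE_z$ by $\eta(z)$, integrate over $|z|>R_0-1$, and use $\eta*\eta\lesssim\eta$. This bounds $\int_{|x|>R_0}u^{p+1}\eta$, and we get
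\begin{equation}\label{center}
\int_{B_{R_0}}u^{p+1}\ge n\cE-\frac{CN}{R_0}-C(D^{\frac12}+D^{\frac34})\qquad(R_0\ge2).
\end{equation}

\section{Dynamics of a bubble}
\subsection{Setting}
We call $(\xi,\lambda)$ a \emph{$\delta$-bubble} of $u(t)$ if the function $\varphi(y)=\lambda^au(\xi+\lambda y,t)-Q(y)$ is orthogonal and $|\varphi|\le\delta Q$ on $B_{1/\delta}$. A \emph{bubble} is a $\delta_0$-bubble, where $\delta_0$ is a small absolute constant. The constants in (B1) and in Lemmas \ref{L:Q} and \ref{L:G} do not depend on $\delta_0$. We record three elementary facts.

\smallskip\noindent(B1) By the implicit function theorem, a bubble can be continued as a $C^1$ curve, in both time directions, as long as it remains a $\frac{\delta_0}2$-bubble. Differentiating the orthogonality conditions gives
\[
|\lambda'|+|\xi'|\lesssim\|u_t\|_{L^2(B_\lambda(\xi))},\qquad\lambda(|\lambda'|+|\xi'|)\lesssim\|\varphi\|_{L^\infty(B_1)}.
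\]

\noindent(B2) Two distinct bubbles of $u(t)$ satisfy $|\xi_1-\xi_2|\ge\max(\lambda_1,\lambda_2)/(2\delta_0)$. Indeed, otherwise the two ground states agree up to a factor $1+O(\delta_0)$ on the core of the smaller one. Their parameters are then close, and so they are equal by local uniqueness. For the same reason, distinct curves of bubbles do not meet.

\smallskip\noindent(B3) There are $K_1,\epsilon_1>0$ with the following property. If $u(x,t)=\ell^{-a}$ and $\cD(C_{K_1\ell}(x,t))\le\epsilon_1$, then there is a bubble with $\lambda\le2\ell$ whose center and time lie in $C_{K_1\ell}(x,t)$. This follows by contradiction from the doubling lemma, compactness and \cite{CGS}.

\subsection{Monotonicity of the scale for $n=5$}
We fix a large absolute constant $A\ge10$ and put $d_0=\|\varphi\|_{L^\infty(B_A)}$.

\begin{lem}\label{L:Q}
Let $n=5$. A curve of bubbles of a solution in $\R^5\times[t_1,t_2]$ satisfies
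\[
\lambda(t_1)\le2\lambda(t_2),\qquad|\xi(t_1)-\xi(t_2)|\lesssim\lambda(t_2),\qquad\int_{t_1}^{t_2}\lambda^{-\frac32}d_0\,dt\lesssim\lambda(t_2)^{\frac12}.
\]
\end{lem}
\begin{proof}
We use the time $s\in[s_1,s_2]$ given by $ds=\lambda^{-2}dt$. Let $d(s)$ be the supremum of $d_0$ over $[s-1,s+1]\cap[s_1,s_2]$. Let $m$ be the measure $d(s)\,ds$ on $[s_1,s_2]$ plus unit masses at $s_1$ and $s_2$, and put $d^*=m*\la s\ra^{-5/4}$. We claim that there is $c_*>0$ such that, for any $\theta>0$ and for $\delta_0$ small enough,
\begin{equation}\label{drift}
\lambda_s/\lambda\ge c_*d-\theta d^*.
\end{equation}
We have $\int d^*\lesssim1+\int d$. So \eqref{drift}, applied to the interval $[s,s_2]$ with $\theta$ small, gives
\[
\lambda(s)\le2\lambda(s_2)\exp\Bigl(-\frac{c_*}2\int_s^{s_2}d_0\Bigr).
\]
The lemma follows from this and (B1).

\emph{Step 1: a linear limit.} Suppose that \eqref{drift} fails for a sequence with $\delta_0\to0$. We may assume that it fails at $s=t=0$, with $(\xi,\lambda)=(0,1)$. By (B1), $\epsilon:=d^*(0)\lesssim d(0)/\theta\to0$. Moreover $m([-\sigma,\sigma])\lesssim\epsilon\la\sigma\ra^{5/4}$ for all $\sigma$. Hence the range $|t|\le t_*:=c\epsilon^{-4/5}$ lies inside the time interval. In this range $\psi=(u-Q)/\epsilon$ satisfies $|\psi|\lesssim\la t\ra^{5/4}$ on $B_{A/2}$.

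By convexity, $\psi_t\ge H\psi$. Also $\psi(-t_*)\ge-Q/\epsilon$. For suitable $A$ and $C$, the function $\la t\ra^{5/4}|y|^{-11/4}+C|y|^{-1/4}$ is a supersolution for $\pa_t-H$ in $|y|\ge A/2$. By comparison,
\begin{equation}\label{low}
\psi\ge-C\bigl(\la t\ra^{\frac54}\la y\ra^{-\frac{11}4}+\la y\ra^{-\frac14}\bigr).
\end{equation}
Thus $\psi_t-\Delta\psi\ge-C\la t\ra^{5/4}\la y\ra^{-4}$. Duhamel's formula at the point $(0,t+\varrho^2)$ now gives
\begin{equation}\label{up}
\avg_{B_\varrho}|\psi(t)|\lesssim(\la t\ra+\varrho^2)^{\frac54}\qquad\text{for }|t|+\varrho^2\le t_*.
\end{equation}
Since $u\to Q$ locally uniformly, $\psi$ solves a linear equation whose potential converges to $V$. A subsequence therefore converges locally to a solution of $\psi_t=H\psi$ in $\R^5\times\R$, which satisfies \eqref{low} and \eqref{up}.

\emph{Step 2: its classification.} For real $\sigma\ne0$, the resolvent $(i\sigma-H)^{-1}$ preserves the Schwartz class and depends smoothly on $\sigma$. So the Fourier transform in $t$ of the tempered distribution $\psi$ is supported at zero. By \eqref{up}, we get $\psi=\psi_0+t\psi_1$ with $H\psi_1=0$ and $H\psi_0=\psi_1$.

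Taking $t=\pm\varrho^3$ in \eqref{low} and $t=0$ in \eqref{up}, we find $\avg_{B_\varrho}|\psi_1|\to0$ as $\varrho\to\infty$. Hence $\psi_1\in\cK$. Then $\psi_0+C\la y\ra^{-1/4}$ is positive and superharmonic for large $C$. Its averages are bounded, so $\psi_0$ is bounded by elliptic estimates. It follows that
\[
\psi_0=h+(-\Delta)^{-1}(V\psi_0-\psi_1)=h+O(\la y\ra^{-1})
\]
with a constant $h\ge0$. Testing $H\psi_0=\psi_1$ with $k\in\cK$ gives $\int\psi_1k=h\int Vk$. Since $\int V\pa_iQ=0$ and $\int V\Lambda Q=-a\int Q^p$, we get
\[
\psi_1=-\alpha\Lambda Q,\qquad\alpha=\frac{a\int Q^p}{\|\Lambda Q\|_2^2}\,h\ge0.
\]
The function $\psi_0$ is orthogonal, so it vanishes if $h=0$. By linearity, $c_*\|\psi_0\|_{L^\infty(B_A)}\le\alpha$ with an absolute constant $c_*>0$. The orthogonality conditions show that $\lambda_s(0)/\epsilon\to\alpha$ and $d(0)/\epsilon\to\|\psi_0\|_{L^\infty(B_A)}$. The failure of \eqref{drift} now gives $\alpha\le\alpha-\theta$, a contradiction.
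\end{proof}

\subsection{Response to the background}
Let $Z_0$ be the multiple of $\Lambda Q$ with $Z_0=|y|^{2-n}+O(|y|^{-n})$. Put
\[
Z_1=-(n-2+y\cdot\nabla)Z_0=O(\la y\ra^{-n}),\qquad c_1=\int QZ_1.
\]
Let $g=c(1-|z|^2)_+^2$ and $\Gamma=|z|^{2-n}-(-\Delta)^{-1}g$, with $c$ chosen so that $\Gamma=0$ outside $B_1$. Then $\Gamma>0$ in $B_1$, and $\gamma=\Gamma-\chi|z|^{2-n}$ satisfies $|\gamma|+|\nabla\gamma|\lesssim g$. For large $R$ put
\[
Z_R=Z_0\chi_R+R^{2-n}\gamma(\cdot/R).
\]
This function is supported in $\bar B_R$. It is nonnegative for $|y|\ge10$, and it is comparable to $|y|^{2-n}$ for $10\le|y|\le R/2$. Moreover
\begin{equation}\label{HZ}
HZ_R=R^{-n}g(y/R)+O(R^{2-n}\la y\ra^{-4}){\bf 1}_{B_R}.
\end{equation}
Given a bubble and a radius $r=R\lambda$, we define
\begin{align*}
G&=\lambda^{2-a}\Bigl(\int(Q+\varphi)Z_R\,dy-\frac{c_1}{2-a}\Bigr),\\
\Pi&=r^{-n}\int u\,g\Bigl(\frac{x-\xi}r\Bigr)dx+\lambda^{-a}\int_{|y|>10}{\sf N}(\varphi)Z_R\,dy.
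\end{align*}
The quantity $\Pi$ measures the background. In particular $\Pi\gtrsim\min_{B_r(\xi)}u$.

\begin{lem}\label{L:G}
Consider a curve of bubbles of an ancient solution, and a Lipschitz radius $r(t)\ge\lambda/\delta_0$ with $t\le-r^2$ and $|rr'|\le c_0$, where $c_0$ is a small absolute constant. Then $-C\lambda^{2-a}\le G\lesssim r^{2-a}$, and $G\ge0$ if $n=4$. Furthermore
\[
G'\ge\frac12\Pi-C\lambda^ar^{2-n}-C\begin{cases}r\|u_t\|_{L^2(B_r(\xi))}^2&(n=4),\\\lambda^{-3/2}d_0&(n=5).\end{cases}
\]
\end{lem}
\begin{proof}
The upper bound for $G$ follows from \eqref{kap}, and the lower bound from the sign of $Z_R$. For $n=4$ we have $\int(Q+\varphi)Z_R\ge c\log\delta_0^{-1}-C$, so $G\ge0$.

Put $f=\lambda^{a+2}u_t=H\varphi+{\sf N}(\varphi)$ and $\tilde\Pi=\lambda^a\Pi+R^{2-n}$. For dyadic $1\le\varrho\le R/4$ put $\varphi_\varrho=\avg_{B_\varrho}|\varphi|$, and put $\varphi_R=R^{-n}\int|\varphi|g(y/R)$. Sums below run over these $\varrho$ and $\varrho=R$. We have $\varphi_\varrho\lesssim\varrho^{-a}$ by \eqref{kap}, and $\varphi_R\lesssim\tilde\Pi$.

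The first term of $G$ is the integral of $u$ against
\[
\lambda^{2-n}Z_0\Bigl(\frac{x-\xi}\lambda\Bigr)\chi\Bigl(\frac{x-\xi}r\Bigr)+r^{2-n}\gamma\Bigl(\frac{x-\xi}r\Bigr).
\]
Differentiating it, and using that $Q$ is radial, we get
\[
\lambda^aG'=\int fZ_R-\lambda\xi'\cdot\int\varphi\nabla Z_R+\lambda\lambda'\Bigl(\int\varphi Z_1\chi_R+O(R^{2-n})\Bigr)+O(c_0\lambda^a\Pi).
\]
By \eqref{HZ} and \eqref{kap}, $\int fZ_R=\lambda^a\Pi+O(R^{2-n}+\int_{B_{10}}{\sf N}(\varphi))$. Hence
\begin{equation}\label{Gp}
\lambda^aG'\ge\frac34\lambda^a\Pi-CR^{2-n}-C\int_{B_{10}}\varphi^2-C\lambda(|\lambda'|+|\xi'|)\Bigl(R^{2-n}+\sum\varrho\varphi_\varrho\Bigr).
\end{equation}
If $n=5$, then $\sum\varrho\varphi_\varrho\lesssim1$, and the claim follows from (B1).

Let $n=4$, and put $e=\|f\|_{L^2(B_R)}=\lambda\|u_t\|_{L^2(B_r(\xi))}$. We use the norm $\|\psi\|_*=\sup_{\varrho\ge1}\avg_{B_\varrho}|\psi|$. The operator $\mathcal T=(-\Delta)^{-1}V$ satisfies $\avg_{B_\varrho}|\mathcal T\psi|\lesssim\varrho^{-1}\|\psi\|_*$, and it is compact in this norm. The kernel of $I-\mathcal T$ is $\cK$. So $\|\psi\|_*\lesssim\|\psi-\mathcal T\psi\|_*$ for orthogonal $\psi$.

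We apply this to $\psi=\varphi\chi_R$, for which
\[
\psi-\mathcal T\psi=(-\Delta)^{-1}\bigl(({\sf N}(\varphi)-f)\chi_R-2\,{\rm div}(\varphi\nabla\chi_R)+\varphi\Delta\chi_R\bigr).
\]
The average of $|x-y|^{-2}$ over $x\in B_\varrho$ is $O((\varrho+|y|)^{-2})$. Therefore
\[
\avg_{B_\varrho}|\psi-\mathcal T\psi|\lesssim(R/\varrho)^{\frac12}e+\tilde\Pi+\delta_0\varrho^{-2}\|\psi\|_*.
\]
This gives first $\|\psi\|_*\lesssim R^{1/2}e+\tilde\Pi$, and then
\[
\varphi_\varrho\lesssim(R/\varrho)^{\frac12}e+\min(\tilde\Pi,\varrho^{-1}),\qquad\sum\varrho\varphi_\varrho\lesssim Re+(R\tilde\Pi)^{\frac12}.
\]
Interior elliptic estimates give
\[
\int_{B_{10}}\varphi^2\lesssim\min(\delta_0^2,Re^2+\tilde\Pi^2)\le Re^2+\delta_0\tilde\Pi.
\]
Since $\lambda(|\lambda'|+|\xi'|)\lesssim e$, the last two terms of \eqref{Gp} are bounded by $\frac14\tilde\Pi+CRe^2$. The proof is completed.
\end{proof}

\subsection{Regions of small dissipation}
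\begin{lem}\label{L:iso}
Let $u_k$ be solutions, each of which is bounded on $\R^n\times(-\infty,1]$.

{\rm(i)} Suppose that $u_k\ge c>0$ on $C_2(0,0)$ and that $\pa_tu_k$ converges in $L^2(C_2(0,0))$ to a bounded function. Then $u_k$ is uniformly bounded on $C_1(0,0)$.

{\rm(ii)} Suppose that the dissipation of $u_k$ on each $C_K(0,0)$ tends to zero. Then, along a subsequence, $u_k(\cdot,0)$ converges either to $0$ in $L^1_{\rm loc}$, or locally uniformly to some $Q_{\xi,\lambda}$.

{\rm(iii)} For each $\delta\le\delta_0/2$ there are $K,\epsilon>0$ such that, for ancient solutions, every bubble with $t\le-\lambda^2$ and $\cD(C_{K\lambda}(\xi,t))\le\epsilon$ is a $\delta$-bubble.
\end{lem}
\begin{proof}
We first prove (i) and (ii) under an extra assumption.
\begin{itemize}
\item[(P)] There is $\lambda_0>0$ such that, on each compact part of the region considered and for large $k$, all bubbles with $\lambda\le\lambda_0$ are $\frac{\delta_0}2$-bubbles.
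\end{itemize}

Suppose that (i) fails. By (B3), there are bubbles with $\lambda\to0$ near $C_1(0,0)$. By (B1), $|\lambda'|+|\xi'|\lesssim\lambda^{n/2}+o(1)$, where $o(1)$ is taken in $L^2(dt)$. So these bubbles can be continued backward for a unit time, with $\lambda\to0$ and with displacement $o(1)$. We integrate Lemma \ref{L:G} with a fixed small $r$, using Lemma \ref{L:Q} if $n=5$. This gives $c\le Cr^{2-a}+o(1)$, with $C$ independent of $r$, which is impossible.

In (ii), suppose that $\int_Bu_k(\cdot,0)\ge c>0$ for some ball $B$. The same then holds, with $c/2$, at any fixed earlier time. By Duhamel's formula, $u_k$ is bounded below on compact subsets of $\{t\le0\}$. By (i) it is locally bounded, and the limit is a positive stationary solution.

Suppose that (iii) fails for sequences with $K\to\infty$ and $\epsilon\to0$. Call a bubble bad if it is not a $\delta$-bubble. If $C_{K\lambda/2}(\xi,t)$ contains a bad bubble of scale at most $\lambda/2$, we pass to that bubble. This process stops, because each solution is bounded. After rescaling, we have a bad bubble $(0,1)$ at $t=0$, and (P) holds with $\lambda_0=\frac12$. By (ii), $u_k(\cdot,0)$ converges to a ground state, which is $Q$ by orthogonality. This is a contradiction.

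Finally, (iii) implies (P) under the hypotheses of (i) or (ii).
\end{proof}

\begin{lem}\label{L:two}
For $c>0$ there are $K,\epsilon>0$ with the following property. Let $u$ be ancient, $\ell>0$ and $t\le-K^2\ell^2$. Let $B$ be a ball and $B'$ its $K\ell$-neighborhood. Suppose that
\[
\cD\bigl(B'\times(t-K^2\ell^2,t)\bigr)+\ell^2\int_{B'}u_t(t)^2\le\epsilon,\qquad\int_{B\cap\{u>\ell^{-a}\}}u(t)^{p+1}\ge S+c.
\]
Then $u(t)$ has two distinct bubbles with centers in $B'$ and scales at most $3\ell$.
\end{lem}
\begin{proof}
We argue by contradiction, with $\ell=1$, $K\to\infty$ and $\epsilon\to0$. Let $x$ be within a bounded distance from $B$, with $u(x,t)=\ell_x^{-a}>1$. We continue the bubble given by (B3) up to the time $t$, using (B1) and Lemma \ref{L:iso}(iii). This gives a bubble of $u(t)$ with $\lambda\le3\ell_x$ and $|\xi-x|\le K_2\ell_x$, where $K_2=K_1+1$. By assumption, it is the same bubble for all $x$. We take $\xi=0$. Then
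\[
B\cap\{u>1\}\subset\bar B_{K_2},\qquad u(x,t)\lesssim|x|^{-a}\quad\text{on }B_{8K_2}.
\]
By Lemma \ref{L:iso}(iii), $\lambda^au(\lambda y,t)\to Q$ locally uniformly. The lower bound $S+c$ therefore forces $\lambda\to0$. Choose $r\to0$ with $r/\lambda\to\infty$ so slowly that $\int_{B_{2r}}u^{p+1}\to S$.

Now apply Lemma \ref{L:iso}(ii) at any scale $\varrho\in[r,2K_2]$. The second alternative is impossible, because $\lambda/\varrho\to0$. Together with the pointwise bound, this shows that $\int_{\varrho/2<|x|<2\varrho}u^{p+1}\to0$, uniformly in $\varrho$.

Let $\zeta$ be a cut off function which equals $1$ for $2r\le|x|\le K_2$ and is supported in $r\le|x|\le2K_2$. Then
\[
\int|\nabla(\zeta u)|^2=\int\zeta^2u^{p+1}-\int\zeta^2uu_t+\int u^2|\nabla\zeta|^2\le o(1)\int|\nabla(\zeta u)|^2+o(1).
\]
For the first term we used the H\"older and Sobolev inequalities on each dyadic annulus, and then Hardy's inequality. Hence $\int_{B_{K_2}}u^{p+1}\to S$, a contradiction.
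\end{proof}

\section{Bound of the energy}
\subsection{A pair of bubbles}
Let $u$ be ancient and $r>0$. Let $J$ be a bounded interval with right endpoint $t_2\le-r^2$. Let $B$ be a ball, $B'$ its $2r$-neighborhood, and $b(t)=\min_{\bar B'}u(t)$. We say that $t$ is a \emph{pair time} if $u(t)$ has two distinct bubbles with centers in $B$ and $|\xi_1-\xi_2|\le\theta r$. Here $\theta$ is a small absolute constant.

\begin{lem}\label{L:pair}
Suppose that $t_2$ is a pair time, and let $\lambda_*$ be the larger of the two scales.

{\rm(i)} Let $n=5$. If all bubbles in $B'\times J$ with $\lambda\le2\lambda_*$ are $\frac{\delta_0}2$-bubbles, then $\int_Jb\lesssim\lambda_*^{1/2}$.

{\rm(ii)} Let $n=4$. Suppose that all bubbles in $B'\times J$ with $\lambda\le r$ are $\frac{\delta_0}2$-bubbles, and that each subinterval of $J$ of length $r^2$ contains a pair time. If $\cD(B'\times J)$ is below a small absolute constant, then $\int_Jb\lesssim r$.
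\end{lem}
\begin{proof}
Consider two distinct bubbles at distance $h\le3\theta r$. By (B2), $Q_{\xi_1,\lambda_1}$ is much smaller than $u$ on $B_{\lambda_2}(\xi_2)$. This ball therefore contributes at least $c\lambda_2^ah^{2-n}$ to $\Pi_1$. The same holds with the indices exchanged. So, for $\theta$ small and with the radius $r$,
\begin{equation}\label{abs}
C(\lambda_1^a+\lambda_2^a)r^{2-n}\le\tfrac14(\Pi_1+\Pi_2),
\end{equation}
where $C$ is the constant of Lemma \ref{L:G}.

(i) By Lemma \ref{L:Q} and (B2), both bubbles can be continued over $J$, with scales at most $2\lambda_*$ and with distance at most $3\theta r$. We apply Lemma \ref{L:G} to both, with
\[
r(t)=\min\Bigl\{r,\ \bigl((2\lambda_*/\delta_0)^2+c_0(t_2-t)\bigr)^{\frac12}\Bigr\}.
\]
Where $r(t)=r$, we use \eqref{abs}. On the rest of $J$, the integral of $\lambda_i^{3/2}r(t)^{-3}$ is $O(\lambda_*^{1/2})$. The boundary values of $G_i$ and the terms with $d_0$ also contribute $O(\lambda_*^{1/2})$. This proves (i).

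(ii) We may take $r=1$. For a pair as above, put $\mathcal G=G_1+G_2$ and $\Pi=\Pi_1+\Pi_2$. Then
\begin{equation}\label{ode}
\mathcal G'\ge\tfrac14\Pi-C\|u_t\|_{L^2(B')}^2,\qquad0\le\mathcal G\lesssim\min(1,\Pi^{\frac12}).
\end{equation}
Only the last bound needs a proof, and we may assume that $\Pi$ is small. By \eqref{abs}, we have $\lambda_i\lesssim\Pi$ and $\int_{B_{1/2}(\xi_i)}u^3\lesssim\Pi$. Splitting the integral in $G_i$ at $|x-\xi_i|=\varrho$ gives $G_i\lesssim\Pi^{1/3}\varrho^{2/3}+\Pi\varrho^{-2}$. We take $\varrho=\Pi^{1/4}$.

Suppose that the pair exists on $[t,t']$. By \eqref{ode}, the function
\[
k(s)=\mathcal G(s)-C\,\cD(B'\times(s,t'))
\]
satisfies $k'\ge ck_+^2$. Hence
\begin{equation}\label{ode2}
\mathcal G(t)\lesssim\cD(B'\times(t,t'))+(t'-t)^{-1}.
\end{equation}

By (B1), a pair taken at a pair time can be continued over any adjacent interval $I$ with $|I|\,\cD(B'\times I)\le c_2$, where $c_2$ is a small constant. Put $s_0=t_2$. Given $s_j$, let $I_j=[s_j',s_j]$ be the largest such interval in $J$, and put $D_j=\cD(B'\times I_j)$. Unless $I_j$ reaches the left end of $J$, we have $|I_j|=c_2/D_j\ge4$, and we choose a pair time $s_{j+1}\in[s_j',s_j'+1]$. The intervals $I_j$ cover $J$ with overlap at most two.

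For $j\ge1$, the pair taken at $s_j$ exists on $I_j\cup[s_j,s_{j-1}]$. By \eqref{ode2}, it has $\mathcal G(s_j)\lesssim D_{j-1}$. So \eqref{ode} gives $\int_{I_j}b\lesssim D_{j-1}+D_j$. It also gives $\int_{I_0}b\lesssim1$. Summing over $j$ proves (ii).
\end{proof}

\subsection{Choice of a time interval}\label{S:int}
Let $u$ be ancient, $T\ge1$ and $\epsilon>0$. Suppose that $\cE^*:=\sup_{t\le-T}\tilde\cE(t)>3\epsilon$. Choose $t_0\le-T$ with $\tilde\cE(t_0)\ge\cE^*-\epsilon$, and put
\[
I=\Bigl\{t\le t_0;\ \int_t^{t_0}L\le\epsilon\Bigr\},\qquad I'=\Bigl\{t\le t_0;\ \int_t^{t_0}L\le2\epsilon\Bigr\}.
\]
By \eqref{lag},
\begin{equation}\label{quiet}
\int_{I'}D\le6\epsilon,\qquad\cE\ge\cE^*-3\epsilon\quad\text{on }I'.
\end{equation}
If $I$ were unbounded, then $u^2$ would be integrable on $\Omega_z\times(-\infty,t_0)$ for each $z$. Since $u$ has bounded derivatives, this would give $\cE(t)\to0$ as $t\to-\infty$, against \eqref{quiet}. Therefore $I$ is bounded and
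\begin{equation}\label{eps}
\int_IL=\epsilon.
\end{equation}
Both $I$ and $I'\setminus I$ have length at least $c\epsilon N^{-2/9}$. For $n=4$ their length is at least $c\epsilon$.

\begin{pro}\label{P:N}
There is an absolute constant $N_0$ such that $N(u)\le N_0$ for all ancient solutions.
\end{pro}
\begin{proof}
Suppose that $N\to\infty$ along a sequence of solutions. We take $T=1$. By \eqref{lag}, we may translate so that $\cE^*\ge N/2$. We fix $R_0$ so large that the second term in \eqref{center} is at most $N/2$, and we put $B=B_{R_0+1}$. Next we fix $\epsilon$ so small that \eqref{quiet} gives the smallness of dissipation required in Lemmas \ref{L:iso}(iii), \ref{L:two} (with $c=S$) and \ref{L:pair}. Finally we fix $r\le1$, small compared with $\epsilon$. We take $b$ to be the minimum of $u$ over $\bar B_{R_0+3}$.

Call $t$ good if $D(t)\le N^{1/4}$. The other times in $I'$ have measure $O(N^{-1/4})$. At a good time $t\in I$, we have by \eqref{center}
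\[
\int_{B_{R_0}}u^{p+1}\ge N,\qquad\beta(t):=\int_{B_{R_0}}u^p\lesssim N^{\frac18}.
\]
Define $\ell$ by $\ell^{-a}=N/(2\beta(t))$, so that $\ell\lesssim N^{-7/12}$. The integral of $u^{p+1}$ over $B_{R_0}\cap\{u>\ell^{-a}\}$ is at least $N/2$. So some ball of radius $\theta r/4$ carries more than $2S$ of it. We have $\ell^2\ll|I'\setminus I|$ and $\ell^2D(t)\to0$, so Lemma \ref{L:two} applies. Thus
\begin{equation}\label{good}
\text{each good }t\in I\text{ is a pair time, with }\lambda_*^a\lesssim\beta(t)/N.
\end{equation}
The assumptions on small bubbles in Lemma \ref{L:pair} hold by Lemma \ref{L:iso}(iii), since the relevant cylinders have their times in $I'$.

Take a good time $t_2\in I$ with $t_0-t_2\lesssim N^{-1/4}$, and put $J=I\cap(-\infty,t_2]$. By \eqref{lag}, $\int_{t_2}^{t_0}L\to0$. If $n=4$, then \eqref{Lb} and Lemma \ref{L:pair}(ii) give $\int_JL\lesssim r\ll\epsilon$. This contradicts \eqref{eps}.

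Let $n=5$. Put
\[
J_j=[t_2-j-1,t_2-j],\qquad b_j=\int_{J\cap J_j}b,\qquad B_j=\sum_{i\ge j}b_i.
\]
By Lemma \ref{L:pair}(i), $B_0\lesssim(\beta(t_2)/N)^{1/3}$. Duhamel's formula gives $\int_{J_{j+2}}\beta\lesssim\min_{J_j}b$. So if $J_{j+2}\subset J$, then $J_{j+2}$ contains a good time with $\beta\lesssim b_j$. We apply Lemma \ref{L:pair}(i) up to that time and get
\[
B_{j+3}\lesssim(b_j/N)^{\frac13}.
\]
Consider the indices $j$ with $2^{-k-1}<B_j\le2^{-k}$. All but the last three of them satisfy $b_j\gtrsim N2^{-3k}$, so their number is $O(1+4^k/N)$. By H\"older's inequality, they contribute $O(2^{-7k/9}+2^{-k/3}N^{-2/9})$ to $\int_Jb^{7/9}$. Summing over $k$ and using \eqref{Lb}, we get
\begin{equation}\label{sum}
\int_JL\lesssim N^{\frac29}B_0^{\frac79}+B_0^{\frac13},\qquad B_0\lesssim(\beta(t_2)/N)^{\frac13}.
\end{equation}
Here $B_0\lesssim N^{-7/24}$, and $\frac29-\frac79\cdot\frac7{24}=-\frac1{216}$. Hence $\int_IL\to0$, which contradicts \eqref{eps}.
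\end{proof}

\subsection{Behavior as $t\to-\infty$}
Let $u$ be ancient. Proposition \ref{P:N} applies to every $u_R$. So, for any compact interval $J\subset(-\infty,0)$,
\begin{equation}\label{unif}
\sup_{R>0,\ z\in\R^n}\int_J\int_{B_1(z)}\bigl(|\nabla u_R|^2+u_R^{p+1}+|\pa_tu_R|^2\bigr)<\infty,
\end{equation}
with a bound which depends only on $J$.

It follows that $F_\infty=\lim_{t\to-\infty}F_{x_0,T}(t)$ is finite. It does not depend on the center: the center for $u_R$ is $(x_0/R,T/R^2)$, and \eqref{unif} makes time averages of $F$ uniformly continuous in the center. Thus $F_{x_0,T}\le F_\infty$ for all centers. Also $F_\infty>0$. Indeed, otherwise $w$ would be stationary for the center $(0,0)$, and then $u$ could not be bounded and positive.

Since $\iint w_\tau^2\rho<\infty$, \eqref{GK3} and \eqref{unif} show that, as $R\to\infty$,
\[
|x||\nabla u_R|\to0,\qquad2t\,\pa_tu_R+x\cdot\nabla u_R+au_R\to0\qquad\text{in }L^2_{\rm loc}(\{t<0\}).
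\]
By \eqref{unif}, a subsequence of $u_R$ converges in $L^p_{\rm loc}$ to a function $U(t)$, and $\pa_tu_R\to U'$ in $L^2_{\rm loc}$. The limit satisfies $U'=U^p$ and $2tU'+aU=0$. So there are two cases.

\smallskip\noindent\emph{Case A: $U=\kappa(-t)^{-a/2}$ for some subsequence.} Then $u_R$ is locally bounded below by Duhamel's formula, and locally bounded above by Lemma \ref{L:iso}(i). By \eqref{GK1},
\begin{equation}\label{caseA}
nF_\infty=(\pi(n-2))^{\frac n2}<(\pi n(n-2))^{\frac n2}\frac{\Gamma(n/2)}{\Gamma(n)}=S.
\end{equation}
In this formula $\Gamma$ is Euler's function.

\smallskip\noindent\emph{Case B: $u_R\to0$ as $R\to\infty$.} Then $\pa_tu_R\to0$ in $L^2_{\rm loc}$. By \eqref{GK1} and \eqref{GK2}, the measures $u_R^{p+1}dxdt$ and $|\nabla u_R|^2dxdt$ both converge to $nF_\infty\,\delta_{x=0}\,dt$ in $\{t<0\}$.

\begin{pro}\label{P:one}
In Case B we have $F_\infty\le S/n$.
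\end{pro}
\begin{proof}
Suppose that $nF_\infty=S+3c$ with $c>0$. We apply Section \ref{S:int} to $u_R$ and let $R\to\infty$. Now $N\le N_0$. We fix $R_0$ so that the second term in \eqref{center} is at most $c/2$. We put $B=B_{R_0+1}$, $r=(2R_0+2)/\theta$ and $T=r^2$. Then we fix $\epsilon$ small in terms of $c$ and $r$.

On any fixed time interval, the average of $\cE$ has lower limit at least $F_\infty$, by \eqref{Eid}. Also $\cE-\tilde\cE\to0$ there, by \eqref{cyl} and dominated convergence. Hence $\cE^*\ge F_\infty-o(1)$.

By scale invariance, $\cD(C_K(0,t))\to0$ for each $K$, uniformly in $t\le-T$. By Lemma \ref{L:err}, it follows that $\delta_R:=\sup_{t\le-T}\int_{t-1}^tD\to0$. Call $t$ good if $D(t)\le\delta_R^{1/2}$. The other times have measure $o(1)$ in each unit interval.

At good times in $I$, \eqref{center} and \eqref{quiet} give $\int_{B_{R_0}}u_R^{p+1}\ge S+2c$. This excludes the second alternative of Lemma \ref{L:iso}(ii). So $u_R(t)\to0$ in $L^1_{\rm loc}$, uniformly over the good times in $I$, and hence over all of $I$. Thus $\sup_Ib\to0$. Testing \eqref{eq} with a cut off function shows that $\beta(t)=\int_{B_{R_0}}u_R^p\to0$ at good times. Lemma \ref{L:two}, with $\ell^{-a}=c/\beta(t)$, now gives \eqref{good}.

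Take a good time $t_2\in I$ with $t_0-t_2\to0$. If $n=4$, then Lemma \ref{L:pair}(ii) and \eqref{Lb} give $\int_IL\lesssim r\sup_Ib^\delta+o(1)\to0$. If $n=5$, the proof of \eqref{sum} applies, and $\int_IL\to0$ because $\beta(t_2)\to0$. In both cases this contradicts \eqref{eps}.
\end{proof}

\section{Proof of Theorem \ref{T1}}
By the maximum principle, we may assume that $u>0$.

\subsection{Case B}
We show that $F_\infty=S/n$, and that $u$ is $Q$ or $Q^\pm$ up to the symmetries.

\emph{Step 1: decay.} We claim that
\begin{equation}\label{far}
\sup_{-|x|^2\le t\le0}|x|^au(x,t)\to0\qquad\text{as }|x|\to\infty.
\end{equation}
Consider $u_R$ and centers with $\frac12\le|x_0|\le2$ and $-2\le T\le0$. The energy of $u_R$ concentrates at $x=0$. So the average of $F_{x_0,T}(T-s)$ over $\delta<s<2\delta$ is at most $Ce^{-c/\delta}+o(1)$, uniformly in the center. By monotonicity, the same bound holds for $F_{x_0,T}(T-s)$ with $s\le\delta$.

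Suppose that $u_R$ is unbounded on $\{\frac34\le|x|\le\frac32,\ -\frac32\le t\le0\}$. The doubling lemma then gives a positive ancient solution as a limit of rescalings. Its energy $F$ vanishes identically, because \eqref{unif} controls the tails of the integrals. This contradicts the positivity of its $F_\infty$. Hence $u_R$ is bounded on that set. It then tends to zero uniformly on $\{|x|=1,\ -1\le t\le0\}$, which is \eqref{far}.

\emph{Step 2: finite energy.} Fix $t$, and let $s=T-t\to\infty$ in $F_{0,T}(t)\le F_\infty$. By \eqref{far}, $u^{p-1}=o(|x|^{-2})$ at infinity. Hardy's inequality with the Gaussian weight reads
\[
\int\frac{u^2}{|x|^2}\rho\,dx\lesssim\int\Bigl(|\nabla u|^2+\frac{u^2}s\Bigr)\rho\,dx.
\]
So the term $u^{p+1}$ in $F$ can be absorbed outside a fixed ball. We conclude that $u(t)\in\dot H^1$ and $E(u(t))\le F_\infty\le S/n$.

\emph{Step 3: closeness to the ground states.} For the center $(0,0)$, choose $\tau_k\to-\infty$ so that
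\[
\int\bigl(w_\tau^2+|y|^2|\nabla w|^2+\la y\ra^2w^2\bigr)\rho\to0\qquad\text{at }\tau=\tau_k.
\]
Put $w_k=w(\tau_k)$, and let $\zeta$ be a cut off function which equals $1$ on $B_1$ and is supported in $B_2$. By \eqref{GK1} and \eqref{GK2}, both $\int|\nabla(\zeta w_k)|^2$ and $\int(\zeta w_k)^{p+1}$ tend to $nF_\infty>0$. The Sobolev inequality gives $nF_\infty\ge S$. Hence $F_\infty=S/n$, and $\zeta w_k$ is an extremizing sequence. By \eqref{far} and Hardy's inequality,
\[
\frac Sn\ge E(w_k)=\frac Sn+\Bigl(\frac12-o(1)\Bigr)\|\nabla((1-\zeta)w_k)\|_2^2+o(1).
\]
So $(1-\zeta)w_k\to0$ in $\dot H^1$. By \cite{Li}, the $\dot H^1$ distance from $u(t_k)$ to the family $\{Q_{\xi,\lambda}\}$ tends to zero, where $t_k=-e^{-\tau_k}$.

\emph{Step 4: convergence.} Near this family we write $u=\lambda^{-a}(Q+\varphi)(\frac{x-\xi}\lambda)$, with $\varphi$ orthogonal and small in $\dot H^1$. Put $\alpha=\int\varphi Y$ and $ds=\lambda^{-2}dt$. By \eqref{coer} and $E(u)\le E(Q)$, we have $\|\nabla\varphi\|_2\lesssim|\alpha|$. The equation for $\varphi$ is
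\[
\varphi_s=H\varphi+{\sf N}(\varphi)+\frac{\lambda_s}\lambda\Lambda(Q+\varphi)+\frac{\xi_s}\lambda\cdot\nabla(Q+\varphi).
\]
Testing it with $\chi\cK$ and with $Y$ gives $|\lambda_s|+|\xi_s|\lesssim\lambda|\alpha|$ and $\alpha_s=\mu\alpha+O(\alpha^2)$. Therefore, starting from $t_k$ with $k$ large, the decomposition persists backward in time, and $\alpha=O(e^{\mu s})$. The parameters converge as $t\to-\infty$, and we may assume that their limit is $(0,1)$. Then $\|u(t)-Q\|_{\dot H^1}=O(e^{\mu t})$, and Lemma \ref{L:pm} completes Case B.

\subsection{Case A}
By Proposition \ref{P:MZ}, it is enough to show that $|t|^{a/2}\|u(t)\|_\infty$ is bounded. Suppose that it is not. The doubling lemma with two-sided cylinders then gives a bounded positive solution $\tilde u$ in $\R^n\times\R$, as a limit of rescalings of $u$. By \eqref{unif} and \eqref{caseA}, we have $F_\infty(\tilde u)\le F_\infty(u)<S/n$.

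We apply Lemma \ref{L:err} and Proposition \ref{P:N} to the rescalings and time translates of $\tilde u$. They bound the dissipation of $\tilde u$ on $B_R\times(-R^2,R^2)$ independently of $R$. Thus $\tilde u_t\in L^2(\R^n\times\R)$, and so $\pa_t\tilde u_R\to0$ in $L^2_{\rm loc}(\{t<0\})$. Hence $\tilde u$ is in Case B, and $F_\infty(\tilde u)=S/n$. This contradiction completes the proof of Theorem \ref{T1}.\qed

\section{Proof of Theorem \ref{T2}}
Suppose that the inequality fails for every constant $k$. We consider the first time at which equality holds with the constant $k$, and we rescale and translate. This gives solutions $u_k$ on intervals $(-T_k',T_k)$ with
\[
T_k,T_k'\to\infty,\qquad u_k\le1\ \text{ for }t\le0,\qquad u_k(0,0)\to1,\qquad\|u_k(-T_k')\|_\infty\le\tfrac1k.
\]

Consider a locally uniform limit of $u_k(x+x_k,t+t_k)$, where $t_k\le0$ and $t_k+T_k'\to\infty$. It is described by Theorem \ref{T1}. It cannot be the ODE solution, by Lemma \ref{L:kap}, and it cannot be $Q^+$, by \eqref{crit}. Indeed, in either case $T_k$ would be bounded. So it is $0$, $Q$ or $Q^-$, up to the symmetries.

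For $(x_k,t_k)=(0,0)$, the limit attains its supremum at $(0,0)$, so it is $Q$. Thus $u_k(0)$ has a bubble with $(\xi,\lambda)\to(0,1)$. We continue it backward. Let $t_k\le0$ be any time such that the curve of bubbles exists on $[t_k,0]$. By Lemma \ref{L:Q} and $u_k\le1$, we have $\frac12\le\lambda\le3$ and $|\xi|\lesssim1$ on this interval. In particular $t_k+T_k'\to\infty$, because the initial data tend to zero.

We claim that any limit of $u_k(x,t+t_k)$ is a ground state. If $t_k$ is bounded, this limit is $Q$. If $t_k\to-\infty$, it is a solution in $\R^5\times\R$ which has a bubble at all $t\ge0$. So it is neither $0$ nor $Q^-$, and the claim follows.

Hence, for large $k$, the bubble is a $\frac{\delta_0}2$-bubble at all such times $t_k$. By (B1), it can be continued down to the initial time. This contradicts $t_k+T_k'\to\infty$, and Theorem \ref{T2} is proved.\qed

\begin{thebibliography}{99}
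\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991).
\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989).
\bibitem{CM} G. Catino, D. D. Monticelli, Semilinear elliptic equations on manifolds with nonnegative Ricci curvature, preprint (2022).
\bibitem{CFP} G. Ciraolo, A. Farina, C. C. Polvara, Classification results, rigidity theorems and semilinear PDEs on Riemannian manifolds: a $P$-function approach, preprint (2024).
\bibitem{CMR1} C. Collot, F. Merle, P. Rapha\"el, Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions, Comm. Math. Phys. 352 (2017).
\bibitem{CMR2} C. Collot, F. Merle, P. Rapha\"el, Stability of type I blow up for the energy critical heat equation, C. R. Math. Acad. Sci. Paris 355 (2017).
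\bibitem{dPMW} M. del Pino, M. Musso, J. Wei, Type II blow-up in the 5-dimensional energy critical heat equation, Acta Math. Sin. 35 (2019).
\bibitem{Di} W. Ding, On a conformally invariant elliptic equation on $\R^n$, Comm. Math. Phys. 107 (1986).
\bibitem{FK} M. Fila, J. R. King, Grow up and slow decay in the critical Sobolev case, Netw. Heterog. Media 7 (2012).
\bibitem{FY} M. Fila, E. Yanagida, Homoclinic and heteroclinic orbits for a semilinear parabolic equation, Tohoku Math. J. 63 (2011).
\bibitem{FHV} S. Filippas, M. A. Herrero, J. J. L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, Proc. R. Soc. Lond. A 456 (2000).
\bibitem{GK} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem{Ha} J. Harada, A higher speed type II blowup for the five dimensional energy critical heat equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020).
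\bibitem{JK} U. Jeong, T. Kim, Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6, arXiv:2609.27683.
\bibitem{KM} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, arXiv:2404.04247.
\bibitem{Ki} T. Kim, No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions, arXiv:2608.22447.
\bibitem{Li} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, part 1, Rev. Mat. Iberoam. 1 (1985).
\bibitem{MZ} F. Merle, H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, Comm. Pure Appl. Math. 51 (1998).
\bibitem{Ob} M. Obata, The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971).
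\bibitem{PQ} P. Pol\'a\v cik, P. Quittner, Entire and ancient solutions of a supercritical semilinear heat equation, arXiv:1907.07873.
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems I, Michigan Math. J. 55 (2007).
\bibitem{Qu} P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, Duke Math. J. 170 (2021).
\bibitem{Sc} R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, J. Funct. Anal. 263 (2012).
\bibitem{SWZ} L. Sun, J. Wei, Q. Zhang, Bubble towers in the ancient solution of energy-critical heat equation, arXiv:2109.02857.
\bibitem{WW} K. Wang, J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.
\bibitem{WWW} K. Wang, J. Wei, K. Wu, A Liouville theorem for supercritical Fujita equation and its applications, arXiv:2501.03574.
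\bibitem{WZZ} J. Wei, Q. Zhang, Y. Zhou, On Fila--King conjecture in dimension four, J. Differential Equations 398 (2024).
\end{thebibliography}
\end{document}
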